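\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tO}{\widetilde O}

\title{An asymptotically optimal bound on the acyclic edge chromatic index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the acyclic edge chromatic number of every graph $G$ of sufficiently large maximum degree $\D$ satisfies $a'(G)\le \D+\D^{15/16}$. Moreover, the coloring can be chosen so that no bichromatic path has more than $\D^{1/15}$ edges. Thus the conjecture of Fiam\v{c}ik and of Alon, Sudakov and Zaks holds asymptotically, with a polynomial error term. The proof uses vertex labels to confine short bichromatic cycles to narrow bands, and then colors each band by sweeping along it.
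\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be a finite simple graph with maximum degree $\D$. An edge coloring of $G$ is \emph{proper} if edges with a common vertex have different colors, and \emph{acyclic} if in addition no cycle is bichromatic. The least number of colors in an acyclic edge coloring is denoted by $a'(G)$. Clearly $a'(G)\ge\D$. Fiam\v{c}ik \cite{Fi} and Alon, Sudakov and Zaks \cite{ASZ} conjectured that $a'(G)\le\D+2$.

The first linear bound, $64\D$, is due to Alon, McDiarmid and Reed \cite{AMR}. The constant was lowered to $16$ by Molloy and Reed \cite{MR}, to $9.62$ by Ndreca et al.\ \cite{NPS}, to $4$ by Esperet and Parreau \cite{EP}, to $3.74$ by Giotis et al.\ \cite{GKPT}, and to $3.569$ by Fialho, de Lima and Procacci \cite{FLP}. The most recent bound is $3.142(\D-1)+1$, by Kirousis, Livieratos and Singh \cite{KLS}. More is known for sparse graphs. The conjecture holds when the girth is at least $2000\D\ln\D$ \cite{ASZ}, and Cai et al.\ \cite{CPRW} proved it asymptotically for graphs of large constant girth. For complete graphs the problem is tied to perfect $1$-factorizations; see the recent asymptotic result of Cheng and Sgueglia \cite{CS}. A preprint of Shen \cite{Sh} announced the bound $\D+o(\D)$, but the later literature does not treat it as established, and we do not use it.

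The general bounds above rest on the Lov\'asz local lemma or on its algorithmic versions. We shall use it in the following two forms (see \cite{AS}).

\begin{lem}[Local lemma]\label{lll}
Consider finitely many events, each event $A$ being determined by $|A|$ members of a family of independent variables. With positive probability none of the events occurs, provided that one of the following holds.
\begin{enumerate}
\item[\rm a)] Each event has probability at most $p$ and shares variables with at most $1/(4p)$ others, where $p\le1/4$.
\item[\rm b)] For some $0<\sigma\le 1/2$ and every variable, the sum of $\PP(A)e^{2\sigma|A|}$ over the events $A$ involving that variable is at most $\sigma$.
\end{enumerate}
\end{lem}

\noindent Item b) is the general local lemma with weights $\PP(A)e^{2\sigma|A|}$.

Arguments that recolor one edge at a time need $2\D-1$ colors just to be sure that the coloring stays proper. Semi-random methods remove this obstacle, but in dense graphs they meet another one. A bichromatic cycle appears only when its last edge is colored, so in a random order almost all cycles close near the end. Heuristically, when a fraction $\e$ of the edges is left, only a fraction $e^{-c/\e}$ of the otherwise available colors can still be used.

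In this paper we get around both obstacles and prove that
\[
a'(G)\le \D+\D^{15/16}
\]
for all sufficiently large $\D$ (Theorem \ref{main}). This determines the optimal leading constant. It falls short of the conjectured $\D+2$, and it does not improve the known bounds for small $\D$.

Section \ref{smatch} describes an algorithm that colors almost all edges at one vertex. In Section \ref{slabels} we label the vertices and restrict each color to certain pairs of labels, in such a way that short bichromatic cycles can occur only inside narrow bands. In Section \ref{ssweep} we color each band from one end to the other. Cycles then close at a steady rate rather than at the end, and all but a polynomially small fraction of the edges get a color. Sections \ref{sleft} and \ref{smain} deal with the remaining edges and with long cycles.

Throughout, $L$ is a sufficiently large integer and $\e=1/L$. The notation $\tO(\cdot)$ hides a fixed power of $\ln L$. A \emph{short cycle} is a bichromatic cycle with at most $2L$ edges. Besides the usual Chernoff bounds, we use two standard variants.
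\begin{itemize}
\item[(C1)] If the indicators $X_i$ satisfy $\EE\prod_{i\in I}X_i\le\prod_{i\in I}p_i$ for every set $I$, and $\sum p_i\le\nu$, then $\PP(\sum X_i\ge(1+\e)\nu)\le e^{-\e^2\nu/3}$ (see \cite{PS}).
\item[(C2)] If $Y_1,Y_2,\ldots\in[0,\omega]$ are revealed in turn, and the sum of their conditional expectations given the past is always at most $\nu$, then $\PP(\sum Y_i>3\nu)\le e^{-\nu/\omega}$.
\end{itemize}
They follow from $\EE\prod(1+\e X_i)\le e^{\e\nu}$ and $\EE\exp(\sum Y_i/\omega)\le e^{(e-1)\nu/\omega}$, respectively.

\section{Algorithm \textsc{Match}}\label{smatch}

An \emph{instance} is a bipartite graph without isolated vertices, whose edges are called \emph{options}, together with a symmetric relation of \emph{conflict} between disjoint options. Put
\[
K=L^{0.1},\qquad \Lambda=2\ln L+2,
\]
and let $N\ge L^{4.2}$.

\begin{defi}
An instance with at most $L^{20}$ options is \emph{$N$-admissible} if the following hold.
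\begin{itemize}
\item[(A1)] Every vertex lies in at most $N$ options.
\item[(A2)] Every option conflicts with at most $(\Lambda-1)N$ options.
\item[(A3)] Every option conflicts with at most $K$ options at any one vertex. For any two distinct options, at most $K$ options conflict with both.
\end{itemize}
\end{defi}

We want a large random matching with no two options in conflict. To each option $o$ we attach a new object $\hat o$, called its \emph{guard}. Vertices and guards are called \emph{resources}. An option \emph{kills} its two vertices and the guards of all options that conflict with it. By (A3), two distinct resources have at most $K$ common killers. A vertex of $o$ and the guard $\hat o$ have none.

The algorithm runs in continuous time $\tau\in[0,1-\e]$, and all resources are alive at the start. An option is \emph{alive} if its two vertices and its guard are alive. Define
\[
\pi(\tau)=(1-\tau)^2e^{-\Lambda\tau},\qquad \gamma(\tau)=1-\frac{\e}{1-\tau}.
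\]
For a vertex $a$ and an option $o$, let
\[
Z_a=\frac{\#\{\text{options } ab \text{ whose guard and vertex $b$ are alive}\}}{N(1-\tau)e^{-\Lambda\tau}},\qquad
Z_{\hat o}=\frac{\#\{\text{alive killers of }\hat o\}}{N\pi(\tau)}.
\]
Initially $Z_a\le1$ and $Z_{\hat o}\le\Lambda-1$.

\medskip\noindent\textsc{Match}.
\begin{enumerate}
\item Select each alive option at rate $\gamma/(N\pi)$. When an option is selected, the resources that it kills die.
\item Give each alive resource an additional clock of its own, at which it dies. Choose the rate of this clock so that the total death rate is exactly $1/(1-\tau)$ for a vertex and $\Lambda$ for a guard.
\item As soon as some $Z_a$ reaches $1+\e/(1-\tau)$, or some $Z_{\hat o}$ reaches $\Lambda$, \emph{halt} all selections. The clocks of Line 2 go on.
\item Output the set $\mathcal M$ of selected options.
\end{enumerate}

Line 2 is well defined. Before halting, selections kill an alive vertex $a$ at rate $\gamma Z_a/(1-\tau)\le1/(1-\tau)$, and a guard $\hat o$ at rate $\gamma Z_{\hat o}\le\Lambda$. The output is a matching without conflicts. We shall use repeatedly that
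\begin{equation}\label{int}
\int_0^{1-\e}\frac{d\tau}{N\pi(\tau)}\le\frac{e^\Lambda L}{N}=O(L^{-1.2}).
\end{equation}

\begin{lem}\label{halt}
On an $N$-admissible instance, \textsc{Match} halts with probability at most $L^{-100}$.
\end{lem}

\begin{proof}
Let $Z$ be one of the quantities above. It grows continuously between events, and its jumps are downward. Suppose that before halting its drift is at most $s(\tau)$, and the sum over events of (rate)$\times$(jump)$^2$ is at most $v(\tau)$. Since $e^{-x}\le1-x+x^2/2$ for $x\ge0$, for each $\theta>0$ the process
\begin{equation}\label{super}
\exp\Big(\theta\big(Z(\tau)-Z(0)\big)-\theta\int_0^\tau s-\frac{\theta^2}2\int_0^\tau v\Big),
\end{equation}
stopped at halting, is a supermartingale. This remains true if some events are disregarded in computing both $s$ and $v$, because these events can only decrease $Z$.

Let $Z=Z_a$, so that $Z\le2$ before halting. Each option counted by $Z_a$ ceases to be counted at rate exactly $1/(1-\tau)+\Lambda$. This cancels the growth due to the denominator, so we may take $s=0$. By (A3), one event removes at most $K+1$ of these options. Therefore we may take
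\[
v(\tau)=\frac{2Ke^\Lambda}{N(1-\tau)}\cdot\frac{2\Lambda}{1-\tau}\cdot2,
\]
and then $\int_0^\tau v\le V/(1-\tau)$ with $V=\tO(L^{-2.1})$. Choose $\theta=\e/V$. If $Z_a$ reaches its threshold, then (\ref{super}) is at least $\exp(\e^2/2V)$. By the maximal inequality this has probability at most $\exp(-L^{0.09})$.

Now let $Z=Z_{\hat o}$, and disregard the selection of $o$. An option counted by $Z$ then dies at a rate that falls short of $2/(1-\tau)+\Lambda$ by at most $2/(N\pi)$: its own selection kills both of its vertices at once, and the selection of $o$ is omitted. So we may take $s=2\Lambda/(N\pi)$, whose integral is $o(1)$ by (\ref{int}). By (A3), every other event removes at most $3K$ of the options counted. Its jump is thus at most $3Ke^\Lambda L^2/N=O(L^{-0.1})$, and the integral of $v$ is at most some $V'=\tO(L^{-0.1})$. To reach its threshold, $Z$ must increase by at least $1$. With $\theta=1/(2V')$ we see that this has probability at most $\exp(-1/8V')\le\exp(-L^{0.09})$.

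A union bound over the resources completes the proof.
\end{proof}

\begin{lem}\label{marg}
On an $N$-admissible instance, every option $o$ and every set $I$ of at most $1002$ options satisfy
\[
\PP(o\in\mathcal M)\ge\frac{1-\tO(\e)}{N},\qquad \PP(I\subseteq\mathcal M)\le N^{-|I|}.
\]
\end{lem}

\begin{proof}
The option $o$ is alive at time $\tau$ with probability at least $\pi(\tau)\ge e^{-2}L^{-4}$. By Lemma \ref{halt},
\[
\PP(o\in\mathcal M)\ge\int_0^{1-\e}\frac{\gamma(\tau)\,(\pi(\tau)-L^{-100})}{N\pi(\tau)}\,d\tau=\frac{1-O(\e\ln L)}N .
\]

For the second bound we may assume that $I$ is a nonempty matching without conflicts. Its options then have $3|I|$ distinct resources. Prescribe a selection time $\tau_o$ for each $o\in I$, and at time $\tau$ consider the resources of those $o$ with $\tau_o>\tau$. None of them may die. Two resources have at most $K$ common killers, so by inclusion--exclusion the rate at which at least one of them dies is at least the sum of their death rates minus $O(K/(N\pi))$. By (\ref{int}), the joint density of the selection times is at most
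\[
\prod_{o\in I}\frac1{N\pi(\tau_o)}\cdot\prod_{o\in I}\pi(\tau_o)\cdot\exp\big(O(L^{-1.1})\big).
\]
Integrating over $[0,1-\e]^{I}$ gives at most $N^{-|I|}$.
\end{proof}

\begin{rema}
The clocks of Line 2 are a continuous version of the equalizing coin flips of the semi-random method \cite{MRb}. General theorems on conflict-free matchings are due to Delcourt and Postle \cite{DP} and to Glock et al.\ \cite{GJKKL}. We give a direct argument because we need explicit error terms when the number of conflicts of an option is of order $N\ln L$.
\end{rema}

\section{Labels and slots}\label{slabels}

Let $H$ be a bipartite graph of maximum degree at most $D$, where $L^{9.25}\le D\le L^{10}$. The vertices on its two sides are called \emph{rows} and \emph{columns}. Fix a prime $q\in[L^{2.01},2L^{2.01}]$ and set
\[
W=\lceil L\ln L\rceil,\quad B=LW,\quad M=qB,\quad \mu=\Big\lceil\frac{(1+\e)D}{Mq}\Big\rceil,\quad m=L\mu.
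\]
Then $L^{3.2}\le\mu\le L^4$ and $W\mu=\tO(m)$. We identify $\Z_M$ with $\{0,\dots,M-1\}$ and cut it into $q$ \emph{pieces}. For $0\le j<q$, piece $j$ is the interval $\{jB,\dots,(j+1)B-1\}$.

For each $\alpha\in\{0,\dots,M-1\}$ take $\lceil(1+\e)\mu q\rceil$ colors $c$ and give them the \emph{shift} $\alpha_c=\alpha$. The total number of colors is $(1+O(\e))D$. Each color also gets a vector $w_c\in\mathbb R^2$, and we put
\[
f_c(\xi)=w_c\cdot(\cos2\pi\xi,\sin2\pi\xi),\qquad
F_c(j)=\Big\lfloor q\Big(f_c\Big(\frac jq\Big)+\frac{\alpha_c}{2LM}\Big)\Big\rfloor \bmod q .
\]

\begin{lem}\label{palette}
The vectors can be chosen so that $|w_c|\le10\ln L$ for every $c$, and so that for all $\alpha$, $j$ and $F\in\Z_q$ at least $\mu$ colors $c$ have $\alpha_c=\alpha$ and $F_c(j)=F$.
\end{lem}

\begin{proof}
Choose all coordinates independently from the centered normal law of variance $\ln L$. Then $\PP(|w_c|>10\ln L)=L^{-50}$. Each $f_c(\xi)$ is normal with variance $\ln L$, so by Poisson summation its density modulo $1$ is $1+O(L^{-2\pi^2})$. Hence the number of colors for a given triple $(\alpha,j,F)$ is binomial with mean at least $(1+\e/2)\mu$. Since $\e^2\mu\ge L^{1.2}$, the Chernoff bound and a union bound finish the proof.
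\end{proof}

Fix such vectors. For every triple $(\alpha,j,F)$ choose exactly $\mu$ of these colors and call them \emph{active on piece $j$}. Two distinct colors $c,c'$ are \emph{close on piece $j$} if both are active on it, $F_c(j)=F_{c'}(j)$, and $\alpha_c,\alpha_{c'}$ are at distance less than $W$ in $\Z_M$. On a given piece, each color is close to fewer than $2W\mu$ others.

Suppose now that every vertex $v$ of $H$ has a \emph{label} $(x(v),y(v))\in\Z_M\times\Z_q$.

\begin{defi}
The \emph{window} of a column $v$ and a color $c$ is $\{x(v)+\alpha_c+t:0\le t<W\}\subset\Z_M$. The pair $(v,c)$ is a \emph{slot} if its window lies inside a single piece $j$ and $c$ is active on that piece. A row $u$ adjacent to $v$ is \emph{eligible} for this slot, at \emph{age} $t$, if
\[
x(u)=x(v)+\alpha_c+t\quad\text{with }0\le t<W,\qquad y(u)=y(v)+F_c(j).
\]
\end{defi}

The coordinate $x$ alone would allow many cycles that wind around $\Z_M$. The next lemma shows that the coordinate $y$ rules them out: along such a cycle the terms $f_c$ cancel, and what remains of $F_c$ records the winding number.

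\begin{lem}\label{close}
Consider a proper partial coloring of $H$ in which an edge $uv$ has color $c$ only if $u$ is eligible for $(v,c)$. Then all rows of a short cycle lie in one piece, and the two colors of the cycle are close on that piece.
\end{lem}

\begin{proof}
Let the cycle be $u_1v_1\dots u_\ell v_\ell$ with $\ell\le L$, where the $u_i$ are rows, $u_iv_i$ has color $c$ and $v_iu_{i+1}$ has color $c'$. Let $j_i$ be the piece containing $x(u_i)$, and let $\delta$ be the integer $\alpha_{c'}-\alpha_c$. We have $x(u_{i+1})-x(u_i)\equiv\delta+\delta_i\pmod M$ with $|\delta_i|<W$. Hence
\begin{equation}\label{wind}
\ell\delta+\sum_i\delta_i=aM
\end{equation}
for an integer $a$ with $|a|\le\ell$. Adding up the changes of $y$ around the cycle gives
\begin{equation}\label{fiber}
\sum_i\big(F_{c'}(j_i)-F_c(j_i)\big)\equiv0\pmod q.
\end{equation}

Suppose that $\ell$ does not divide $a$, and put $\xi_i=x(u_1)/M+(i-1)a/\ell$. The $\xi_i$ form a complete progression modulo $1$ with nonzero step, so $\sum_if_c(\xi_i)=\sum_if_{c'}(\xi_i)=0$. By (\ref{wind}), $|\delta-aM/\ell|<W$. So, modulo $1$, the point $x(u_i)/M$ is within $2LW/M=2/q$ of $\xi_i$, and $j_i/q$ is within $3/q$ of $\xi_i$. Both functions have Lipschitz constant $O(\ln L)$. Dividing (\ref{fiber}) by $q$, we get
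\[
0\equiv\frac{\ell\delta}{2LM}+O\Big(\frac{L\ln L}q\Big)=\frac a{2L}+o\Big(\frac1L\Big)\pmod 1.
\]
This is impossible, since $1\le|a|\le L$.

Thus $\ell$ divides $a$, and by (\ref{wind}) the two shifts are at distance less than $W$ in $\Z_M$. The windows of $(v_i,c)$ and $(v_i,c')$ therefore intersect. Each lies in a single piece, so $j_i=j_{i+1}$ for all $i$. Now (\ref{fiber}) reads $\ell(F_{c'}(j_1)-F_c(j_1))\equiv0\pmod q$. As $q$ is a prime larger than $\ell$, the colors are close on piece $j_1$.
\end{proof}

\section{Algorithm \textsc{Sweep}}\label{ssweep}

We keep the notation of Section \ref{slabels}, fix an order on the rows, and put $N=(1+\e)m$. The algorithm has stages $s=0,\dots,B-1$, and a row $u$ acts in the stage $s\equiv x(u)\pmod B$. A slot is \emph{current} during the $W$ consecutive stages that correspond to its window. All slots are \emph{open} at the start.

\medskip\noindent\textsc{Sweep}.
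\begin{enumerate}
\item Label the vertices independently and uniformly. Discard the edges at every vertex that has more than $\mu$ neighbors with one label. These edges stay uncolored and play no further part.
\item For $s=0,\dots,B-1$, do Lines 3--6.
\item Each row $u$ of stage $s$ forms an instance. Its options are the open slots $(v,c)$ for which $u$ is eligible, viewed as edges between columns and colors. Two options $(v,c)$ and $(v',c')$ conflict if $v\neq v'$, the colors are close on the piece of $u$, and at the start of the stage $v$ and $v'$ are joined by a path of at most $2L$ edges colored $c$ and $c'$.
\item Independently of the other rows, $u$ runs \textsc{Match} and \emph{proposes} the slots in the output. If its instance is not $N$-admissible, $u$ proposes nothing.
\item Each proposed slot $(v,c)$ is \emph{taken} by the first row $u$ that proposed it. Give $uv$ the color $c$ and close the slot.
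\item Close the other current open slots independently, with probabilities chosen so that, given the state at the start of the stage, each current open slot survives the stage with probability exactly $1-\e$.
\item After the last stage, uncolor the two edges at the last row of every short cycle. Here rows are ordered by stage and then by the fixed order.
\end{enumerate}

In each stage at most $\mu$ rows are eligible for a given slot. By Lemma \ref{marg} each of them proposes it with probability at most $1/m$. So the slot is proposed with probability at most $\mu/m=\e$, and Line 6 is well defined. The output is a proper partial coloring without short cycles.

Call a random coloring \emph{$R$-local} if it is determined by independent random variables attached to the vertices, and the state of each edge depends only on the variables within distance $R$ of it. Each stage uses only information within distance $2L+O(1)$. Hence the output of \textsc{Sweep} is $R$-local with $R=O(BL)=\tO(L^3)$.

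\begin{rema}
Coloring the edges at each row by one random matching, while keeping exact track of the probability that a color is still free at a column, is an idea from online edge coloring \cite{CPW}. Its use here is that, once all earlier rows are colored, a cycle through a new row is caused by just two choices at that row.
\end{rema}

We now show that instances are almost always admissible. In the next two lemmas we condition on the labels. An instance has at most $DW\mu\le L^{16}$ options. It always satisfies (A2): an option conflicts with at most one option of each close color, and $2W\mu\le(\Lambda-1)N$.

\begin{lem}\label{A1}
The instance of a row $u$ violates {\rm(A1)} with probability at most $L^{-50}$.
\end{lem}

\begin{proof}
Consider the slots for which $u$ is eligible and which have a given column, or those which have a given color. In either case there are at most $\mu$ of each age $t$. A slot of age $t$ is open at the stage of $u$ with probability $(1-\e)^t$, so the expected number of open ones is at most $\mu/\e=m$.

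Any row proposes at most one of these slots. So, for any subset of them, the probability that the row proposes none is at most the product of the individual probabilities. The rows of a stage and the choices in Line 6 are conditionally independent. It follows, stage by stage, that the probability that all slots in the subset stay open is at most the product of their individual probabilities. Now apply (C1), with $\e^2m\ge L^{2.2}$, and a union bound.
\end{proof}

For the next lemma, we reveal the rows one at a time in the order of Line 7. Let $v$ be a column with no edge of color $c$, and let $g\ne c$. Follow the maximal path with colors $c$ and $g$ that starts at $v$. If it ends at a column, we call that column the \emph{tip} $T_g(v,c)$. In particular, the tip is $v$ itself if $v$ has no edge of color $g$. If the path ends at a row, the tip is \emph{lost} and stays lost, since that row never acts again. Tips have the following two properties.
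\begin{itemize}
\item[(T1)] For fixed $c$ and $g$, distinct columns have distinct tips.
\item[(T2)] As long as $v$ has no edge of color $c$, the tip $T=T_g(v,c)$ \emph{moves} only when a row takes the slot $(T,g)$. If that row also takes a slot $(z,c)$, the new tip is the previous value of $T_g(z,c)$. Otherwise the tip is lost.
\end{itemize}
If $(v,c)$ and $(v',g)$ conflict, then $v'=T_g(v,c)$ at the start of the stage.

\begin{lem}\label{A3}
The instance of a row $u$ violates {\rm(A3)} with probability at most $L^{-50}$.
\end{lem}

\begin{proof}
Closeness will refer to the piece of $u$. Fix a slot $(v,c)$ for which $u$ is eligible, and one object of either of the following kinds.
\begin{itemize}
\item[(I)] A column $v'\ne v$ adjacent to $u$. A color $g$ close to $c$ is \emph{hit} when $T_g(v,c)=v'$.
\item[(II)] A slot $(v',c')$ with $c'\ne c$ for which $u$ is eligible. A color $g$ close to both $c$ and $c'$ is \emph{hit} when $T_g(v,c)$ and $T_g(v',c')$ are the same column, different from $v$.
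\end{itemize}
Thus we follow one or two tips for each of at most $2W\mu$ colors, and initially no color is hit. We stop when the stage of $u$ begins, or when one of the fixed slots is taken. An option conflicts with at most one option of each color, and by (T1) no option conflicts with two options of the same color. So (A3) holds if at most $K$ colors are ever hit, for each of the at most $L^{33}$ choices above.

\emph{Tips move few times.} The first move of $T_g(v,c)$ happens when $(v,g)$ is taken. The window of this slot meets the window of $(v,c)$, which contains $x(u)$. So all moves that concern us happen in the $2W$ stages before that of $u$. Given the past, the slot at the present tip is taken in a prescribed stage with probability at most $\e$. With $J=\lceil\ln^2L\rceil$, the probability of $J$ or more moves is therefore at most
\[
\binom{2W+J}{J}\e^J\le\Big(\frac{6}{\ln L}\Big)^J\le e^{-J}.
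\]
The same holds for $T_g(v',c')$. We stop following a color once one of its tips has moved $J$ times. With probability at least $1-L^{-100}$ this affects no color. Let $X$ be the number of colors hit while they are followed.

\emph{One row hits few colors.} For a row $r$, let $n_r$ be the number of followed colors $g$ such that $r$ is eligible for a slot $(T,g)$ at a present tip $T$ of $g$. This number is known before $r$ is revealed. At most $W\mu$ rows are eligible for any slot, so always
\begin{equation}\label{nr}
\sum_rn_r\le2W\mu\cdot2J\cdot W\mu=\tO(m^2).
\end{equation}
Suppose that $g$ is hit for the first time at the row $r$. Then $r$ proposes a slot $(T,g)$ at a tip of $g$, and there are two possibilities.

In the first, exactly one tip moves, and it lands on a column known in advance: on $v'$ in case (I), and on the other tip in case (II). By (T1) and (T2), $r$ must then propose one specific slot of color $c$ or $c'$ as well. This gives at most two possible pairs of proposals.

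In the second, we are in case (II) and both tips were equal to $v$. Then $r$ proposes $(v,g)$, a slot $(z,c)$ and a slot $(z',c')$, where $z'$ is determined by $z$ because of (T1). This gives at most $W\mu$ possible triples of proposals.

Let $\zeta_r$ be the number of colors first hit at $r$, and let $1\le i\le1000$. To bound the $i$-th factorial moment of $\zeta_r$, we use the description above for the first of the $i$ colors. For each of the others we use only that $r$ proposes it at one of at most two columns. The proposals of $r$ depend only on the state at the start of its stage and on its own randomness. So, by Lemma \ref{marg}, the conditional factorial moment given the past is at most
\[
n_r\,(4W\mu)^{i-1}\big(2m^{-(i+1)}+W\mu\, m^{-(i+2)}\big)=\tO(n_r/m^2).
\]
Hence $\EE(\zeta_r^i\mid\text{past})\le a_r$ for $1\le i\le1000$, where $a_r=\tO(n_r/m^2)$. By (\ref{nr}), always $\sum_ra_r\le a$ for some $a=\tO(1)$.

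\emph{Conclusion.} Write $X^k$ as the sum of its increments over the rows and expand each increment by the binomial theorem. This gives
\[
\EE X^k\le2^ka\,\EE(1+X)^{k-1}\qquad(1\le k\le1000).
\]
By induction $\EE X^{1000}=\tO(1)$, and so $\PP(X>K)\le L^{-99}$. A union bound over the choices proves the lemma.
\end{proof}

\begin{lem}\label{sweep}
Each edge of $H$ is uncolored in the output of \textsc{Sweep} with probability $\tO(\e)$.
\end{lem}

\begin{proof}
Let $u$ be the row and $v$ the column of the edge. By (C1), the edge is discarded with probability at most $\e$. The position $x(u)$ is within $W$ of an end of its piece with probability $O(W/B)=O(\e)$. Condition on labels for which neither happens.

Then, for every age $t$, the row $u$ is eligible at that age for exactly $\mu$ slots with column $v$. The expected number of them that are open at the stage of $u$ is
\[
\mu\sum_{t<W}(1-\e)^t\ge(1-\e)m .
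\]
By Lemmas \ref{marg}, \ref{A1} and \ref{A3}, $u$ proposes one of them with probability $1-\tO(\e)$. Another row of the same stage proposes that slot with conditional probability at most $\e$.

It remains to consider Line 7. Suppose that $uv$ has color $c$ and that $u$ is the last row of a short cycle through $uv$, with second color $g$. By Lemma \ref{close}, $g$ is close to $c$. The row $u$ proposed both $(v,c)$ and $(T,g)$, where $T$ is the value of $T_g(v,c)$ just before $u$ is revealed. These two options were not in conflict, so this tip moved earlier in the same stage. For given $c$ and $g$, such a move has probability at most $\e$. Given the move, both slots are proposed with probability at most $m^{-2}$. Summing over $c$ and $g$, we get at most $W\mu\cdot2W\mu\cdot\e m^{-2}=\tO(\e)$.
\end{proof}

To pass to graphs that are not bipartite, we use the classical coloring of a complete graph by sums modulo a prime. Random labels modulo a prime are used in a similar way for linear arboricity in \cite{AS}. Given labels $z(v)\in\Z_P$, with $P$ an odd prime, the \emph{class} of an edge $uv$ is $z(u)+z(v)$. If a cycle of length $2\ell$ alternates between two different classes $b$ and $b'$, then the sum of its labels equals both $\ell b$ and $\ell b'$. Hence $\ell\ge P$. In particular:
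\begin{itemize}
\item[(S)] If $P>L$ and different classes use disjoint sets of colors, then every short cycle lies in a single class.
\end{itemize}

\begin{lem}\label{general}
Let $L^{10.3}\le D_1\le L^{10.5}$. Every graph of maximum degree at most $D_1$ has a random proper partial edge coloring from a fixed set of $(1+O(\e))D_1$ colors with the following properties. It has no short cycles, it is $\tO(L^3)$-local, and each edge is uncolored with probability $\tO(\e)$.
\end{lem}

\begin{proof}
Take a prime $P_0\in(L,2L]$ and put $D=\lceil(1+\e)D_1/P_0\rceil$. Label the vertices independently and uniformly by $\{0,\dots,P_0-1\}$. Discard the edges whose ends have equal labels, and the edges at every vertex with more than $D$ neighbors of one label. Each edge is discarded with probability $O(\e)$.

Each class is now a bipartite graph of maximum degree at most $D$, in which the row of an edge is the end with the smaller label. Run \textsc{Sweep} independently on the classes, with disjoint sets of colors, and apply Lemma \ref{sweep} and (S).
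\end{proof}

\section{Uncolored edges}\label{sleft}

From now on $G$ has large maximum degree $\D$, and $L=\lfloor\D^{2/31}\rfloor$. We intend to give new colors to the uncolored edges. For this it is not enough that there are few of them at each vertex. They must also form few cycles together with the old color classes.

\begin{defi}
Given a proper partial coloring and $\ell\ge2$, an \emph{$\ell$-ring} at an edge $u_1v_1$ is a cycle $u_1v_1u_2v_2\dots u_\ell v_\ell$ in which the edges $u_iv_i$ with $i\ge2$ are uncolored and the $\ell$ edges $v_iu_{i+1}$ all have the same color.
\end{defi}

\begin{lem}\label{partial}
There are a number $d$ with $\e\D\le d=\tO(\e\D)$ and a proper partial coloring of $G$ with $(1+O(\e))\D$ colors and no short cycles, such that
\begin{enumerate}
\item[\rm a)] every vertex lies in at most $d$ uncolored edges;
\item[\rm b)] for $2\le\ell\le200$, there are at most $2\ell d^{\ell-1}$ $\ell$-rings at each edge.
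\end{enumerate}
\end{lem}

\begin{proof}
Take a prime $P\in[L^{5.1},2L^{5.1}]$ and put $D_1=\lceil(1+\e)\D/P\rceil$. By (C1) and Lemma \ref{lll}a), there are labels $z(v)\in\Z_P$ such that every vertex has at most $D_1$ neighbors with each label. Fix such labels. Each class has maximum degree at most $D_1$, and $D_1$ is of order $L^{10.4}$.

Apply Lemma \ref{general} independently to the $P$ classes, with disjoint sets of colors. By (S) there is no short cycle. Let $\rho$, with $\e\le\rho=\tO(\e)$, be an upper bound on the probability that an edge is uncolored, and put
\[
d=3\rho PD_1 .
\]
By (C2), a given vertex violates a) with probability at most $e^{-\rho P}\le\exp(-L^{4.1})$.

Fix an edge $e=u_1v_1$. For a ring at $e$, let $b_i$ be the class of $u_iv_i$, and let $b$ be the class of its colored edges. Summing the labels in two ways gives
\begin{equation}\label{sum}
b_1+\dots+b_\ell\equiv\ell b\pmod P.
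\end{equation}

\emph{The case $\ell=2$.} Let $X_b$ be the number of $2$-rings at $e$ with a given $b$. A $2$-ring is determined by its color, so $X_b\le D_1$. If $b\ne b_1$, then $X_b$ depends only on the colorings of the two different classes $b$ and $2b-b_1$. Conditioning on the first of them gives $\EE X_b\le\rho D_1$. The pairs $\{b,2b-b_1\}$ form a graph of maximum degree $2$, so they split into three families of disjoint pairs. Within a family the $X_b$ are independent. By (C2), with probability at least $1-3e^{-\rho P}$ there are at most $3d+D_1\le4d$ rings.

\emph{The case $3\le\ell\le200$.} Fix $b$, and suppose for the moment that a) holds within distance $400$ of $e$. For any index $j\ge2$, a ring can be specified as follows. Choose its color, in at most $D_1$ ways. Then choose the edges $u_iv_i$ for $i=2,\dots,j-1$ and for $i=\ell,\dots,j+1$, in this order. One end of each of these edges is already known, so there are at most $d$ choices for it. This gives at most $D_1d^{\ell-2}$ possibilities, and does not use that $u_jv_j$ is uncolored.

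If we also prescribe $b_j$, or require $b_j=b_i$ for a given $i\notin\{1,j\}$, then (\ref{sum}) determines the class of the last edge chosen. In that case there are at most $D_1^2d^{\ell-3}$ possibilities. In particular, at most $\ell^2D_1^2d^{\ell-3}$ rings have two equal classes among $b_2,\dots,b_\ell$.

To count the other rings, reveal the coloring of class $b$ first, and then the other classes in a fixed order. Just before a class $h\ne b$ is revealed, call a cycle $u_1v_1\dots u_\ell v_\ell$ a \emph{candidate for $h$} if
\begin{itemize}
\item its edges $v_iu_{i+1}$ all have the same color, of class $b$;
\item exactly one of its edges $u_iv_i$ with $i\ge2$ has class $h$, and the others belong to revealed classes and are uncolored.
\end{itemize}
Once some vertex within distance $400$ of $e$ has more than $d$ uncolored edges in the revealed classes, we declare that there are no further candidates. By the counts above, there are at most $\omega=\ell D_1^2d^{\ell-3}$ candidates for each $h$, and at most $\ell D_1d^{\ell-2}$ in total.

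A candidate becomes a ring with conditional probability at most $\rho$. We apply (C2) with $\nu=\rho\ell D_1d^{\ell-2}$, for which $\nu/\omega=3\rho^2P\ge L^{3.1}$. Except with probability $\exp(-L^{3.1})$, at most $3\nu$ candidates become rings. If a) holds near $e$, then every ring with distinct $b_2,\dots,b_\ell$ is a candidate for the last of these classes to be revealed. Summing over $b$, the number of $\ell$-rings at $e$ is at most
\[
P\big(3\nu+\ell^2D_1^2d^{\ell-3}\big)=\ell d^{\ell-1}+\frac{\ell^2}{9\rho^2P}\,d^{\ell-1}\le2\ell d^{\ell-1}.
\]

\emph{Conclusion.} Let $A_e$ be the event that a) fails within distance $400$ of $e$ or b) fails at $e$. We have shown that $\PP(A_e)\le\exp(-L^{3.05})$. By locality, $A_e$ is determined by variables within distance $\tO(L^3)$ of $e$. So it shares variables with at most $\exp(\tO(L^3))$ other such events, and Lemma \ref{lll}a) applies.
\end{proof}

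\section{An asymptotically optimal bound for acyclic coloring}\label{smain}

We can now prove the main result.

\begin{theo}\label{main}
There is a constant $\D_0$ such that every graph $G$ of maximum degree $\D\ge\D_0$ satisfies
\[
a'(G)\le\D+\D^{15/16}.
\]
Moreover, there is an acyclic edge coloring with at most this many colors in which every bichromatic path has at most $\D^{1/15}$ edges.
\end{theo}

We first extend the coloring of Lemma \ref{partial} to all edges. We then destroy the long cycles by giving new colors to a few random edges, as in \cite{ASZ}.

\begin{lem}\label{complete}
The graph $G$ has a proper edge coloring with $\D+\tO(\D L^{-0.99})$ colors and no short cycles.
\end{lem}

\begin{proof}
Start from the coloring of Lemma \ref{partial}. Give each uncolored edge, independently, a uniformly random color from a set of $k=\lceil dL^{0.01}\rceil$ new colors. There are three kinds of bad events.
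\begin{enumerate}
\item Two adjacent edges get the same new color. This has probability $1/k$, and each edge is involved in at most $2d$ such events.
\item A cycle alternates between one old color and $\ell$ uncolored edges, and these $\ell$ edges get the same new color. This has probability $k^{1-\ell}$. For $\ell\le200$, each uncolored edge is involved in at most $2\ell d^{\ell-1}$ such events. For every $\ell$, it is involved in at most $\D d^{\ell-2}\le Ld^{\ell-1}$ of them.
\item A cycle of $2\ell$ uncolored edges alternates between two new colors. This has probability at most $k^{2-2\ell}$, and each edge is involved in at most $d^{2\ell-2}$ such events.
\end{enumerate}
Put $\beta=d/k\le L^{-0.01}$. For $\sigma=1/2$, the sum in Lemma \ref{lll}b) is at most
\[
2e^2\beta+\sum_{\ell=2}^{200}2\ell e^{\ell}\beta^{\ell-1}+L\sum_{\ell>200}e^\ell\beta^{\ell-1}+\sum_{\ell\ge2}e^{2\ell}\beta^{2\ell-2}=o(1).
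\]
So the coloring can be completed properly without creating any bichromatic cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Start from the coloring of Lemma \ref{complete}, and now call all of its colors old. Put $p=4(\ln\D)/L$ and $k=\lceil100p\D\rceil$. Independently for each edge, with probability $p$ replace its color by a uniformly random one of $k$ new colors.

We apply Lemma \ref{lll}b) with $\sigma=p/4$, so an event $A$ has weight $\PP(A)e^{p|A|/2}$. Note that $p\D/k\le1/100$ and $e^{pL}=\D^4$. We list the bad events, with the total weight of those that involve the variable of a given edge.
\begin{enumerate}
\item Two adjacent edges get the same new color. The weight is at most $2\D p^2k^{-1}e^p\le p/40$.
\item Every second edge of a $2\ell$-cycle has the same old color, and the other $\ell$ edges get the same new color. This event involves only those $\ell$ edges. The weight is at most
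\[
\sum_{\ell\ge2}\D^{\ell-1}p^\ell k^{1-\ell}e^{p\ell/2}\le p/50 .
\]
\item A $2\ell$-cycle alternates between two new colors. The weight is at most
\[
\sum_{\ell\ge2}\D^{2\ell-2}p^{2\ell}k^{2-2\ell}e^{p\ell}\le p/50 .
\]
\item A path with $2L$ edges is bichromatic in the old coloring and none of its edges is recolored. The weight is at most $4L\D(1-p)^{2L}e^{pL}\le4L\D^{-3}=o(p)$.
\item Every second edge of a path with $2L$ edges has the same old color, and the other $L$ edges get the same new color. The weight is at most $4L\D^{L}p^Lk^{1-L}\D^2\le4L\D^3\,100^{1-L}=o(p)$.
\item A path with $2L$ edges alternates between two new colors. The weight is at most $2L\D^{2L-1}p^{2L}k^{2-2L}\D^4\le2L\D^5\,100^{2-2L}=o(p)$.
\end{enumerate}
The total is less than $p/4$, so some outcome avoids all of these events.

The resulting coloring is proper. It has no bichromatic path with $2L$ edges, and hence no bichromatic cycle with more than $2L$ edges. It has no short cycle either: there was none in the old colors, and the events of kinds 2 and 3 exclude all others. So the coloring is acyclic, and its bichromatic paths have fewer than $2L\le\D^{1/15}$ edges. The number of colors is
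\[
\D+\tO(\D L^{-0.99})+O(p\D)\le\D+\D^{15/16},
\]
because $0.99\cdot2/31>1/16$.
\end{proof}

\begin{rema}
The bound on the length of the paths is close to optimal for this number of colors. In an acyclic coloring of a $\D$-regular graph with $\D+k$ colors, each vertex is an end of $\D k$ maximal bichromatic paths and each edge lies in $\D+k-1$ of them. Their average length is thus at least $\D/k$, which is at least $\D^{1/16}$ when $k\le\D^{15/16}$.
\end{rema}

\end{document}
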